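\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\stsyscat}{cat_{stsys}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\stsys}{stsys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\conv}{conv}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\CP{{\mathbb{CP}}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\m{\medskip}

\begin{document}

\title[Stable Systoles and the Cohomology Ring]{Stable Systoles, Stable Norms and the Cohomology Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
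Cup products force inequalities between the stable systoles of a closed orientable manifold $M^n$, $n\ge3$. We prove that there are no other constraints: we determine, up to bounded factors, all possible values of the vector $(\stsys_1,\dots,\stsys_n)$. The equality of the stable systolic category and the rational cup-length is a consequence in the top degree. We also prove a version without loss of constants. The inequalities of Wirtinger type characterize the limits of stable norms, in all degrees simultaneously, if and only if $b_1(M)<n$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge 3$, oriented unless we say otherwise. The stable systoles of $M$ depend on a Riemannian metric, but some relations between them hold for every metric. The basic ones are due to Gromov \cite[7.4.C]{Gr} for $k=n$, where $\stsys_n$ is the volume, and to Bangert and Katz \cite{BK} in general.

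\begin{thm}[Gromov, Bangert--Katz]\label{t:gromov}
Assume that $H^k(M;\R)$ is non-zero and is spanned by products of classes of degrees $k_1,\dots,k_m$. Then there is a constant $C$ such that every metric on $M$ satisfies
\begin{equation}\label{eq:gromov}
\stsys_{k_1}\cdots\stsys_{k_m}\le C\stsys_k .
\end{equation}
\end{thm}

The stable systolic category $\stsyscat M$, which goes back to Katz and Rudyak \cite{KR}, is the largest number of factors in a valid inequality \eqref{eq:gromov} with $k=n=\sum k_i$. It is at least the rational cup-length $\cl_\Q M$. Dranishnikov and Rudyak \cite{DR} proved that the two numbers agree for simply connected manifolds of dimension $\le7$, and they expected them to differ in general. Brunnbauer \cite{Br} had inverted Gromov's theorem for $k_1=\dots=k_m$, and Ryu \cite{Ry} proved the equality for products of real homology spheres.

The category records only lower bounds for the volume. Here we ask for all relations between the stable systoles, and then for all relations between the stable norms themselves. The second question has been studied in degree one: Babenko and Balacheff \cite{BB} realized rational polytopes as unit balls of the stable norm on $H_1$, see also \cite{Jo}.

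\m We now fix the terminology. A {\em graded norm} is a family of norms on the spaces $H^k(M;\R)$, $1\le k\le n$. The dual norms on homology are denoted by the same symbol. Two graded norms are {\em $R$-close} in given degrees if in these degrees each is at most $R$ times the other.

The comass of a $k$-form is the supremum of its values on orthonormal $k$-frames. A metric $g$ defines the {\em comass norm} $\|a\|_g$, the infimum of the comasses of the closed forms in the class $a$. By Federer \cite{Fe}, its dual is the {\em stable norm} $\|z\|_g$, the infimum of the volumes of real cycles in the class $z$. Put $J=\{k\ge1\mid b_k(M)\ne0\}$. For $k\in J$ the {\em stable systole} $\stsys_k(g)$ is the least stable norm of a non-zero element of the integral lattice in $H_k(M;\R)$. Only systoles with $k\in J$ are used.

\begin{defin}\label{d:type}
Let $0\ne z\in H_k(M;\Q)$, $k\in J$. We denote by $S(z)$ the set of tuples $\lambda=(\lambda_j)_{j\in J}$ such that some cup product with exactly $\lambda_j$ factors of degree $j$, for each $j$, takes a non-zero value on $z$. For a tuple $s=(s_j)_{j\in J}$ of positive numbers we write $s^\lambda=\prod s_j^{\lambda_j}$ and
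\[
\Psi_k(s)=\min_{0\ne z\in H_k(M;\Q)}\ \max_{\lambda\in S(z)}s^\lambda .
\]
Products with a single factor are allowed, so $\Psi_k(s)\ge s_k$.
\end{defin}

\begin{defin}\label{d:adm}
Let $P$ be a real polynomial, homogeneous of degree $k\ge 1$, in graded-commuting variables $x_1,\dots,x_N$ of positive degrees. Its {\em Wirtinger norm} $|P|$ is the supremum of the comass of $P(\omega_1,\dots,\omega_N)$ over constant forms $\omega_j$ of degree $\deg x_j$ and comass $\le1$ on a Euclidean space. Restricting to $k$-planes, we may take this space to be $\R^k$. A graded norm is {\em admissible} if for all such $P$
\[
\|P(a_1,\dots,a_N)\|\le|P|\quad\text{whenever }\deg a_j=\deg x_j,\ \|a_j\|\le1 .
\]
\end{defin}

For $\deg x=2$ the classical Wirtinger inequality gives $|x^m|=m!$. The norms of some other monomials are computed in \cite{BKSW,HK}. Comass norms are admissible, because $P$ can be applied to representing forms, and hence so are their limits.

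\m We prove three results.

First, the stable systoles of every metric satisfy $\Psi_k(s)\le Cs_k$ for all $k$, and up to bounded factors every solution of this system is the vector of stable systoles of a metric (Theorem~\ref{t:systoles}). This decides which inequalities \eqref{eq:gromov} hold, for every $k$ and with real exponents. In particular, the dimension and the fundamental group play no role in the theorem of \cite{DR}.

Second, every submultiplicative graded norm is at bounded distance from a comass norm in all degrees except $n-1$ (Theorem~\ref{t:coarse}). The exception cannot be removed (Proposition~\ref{p:codim}).

Third, the closure of the set of comass norms is exactly the set of admissible norms if and only if $b_1(M)<n$. In degrees $\le n-2$ no assumption is needed (Theorem~\ref{t:sharp}).

\m The method of pulling metrics back from a model space is due to Babenko \cite{Bab}. Loop spaces of spheres were used as models in \cite{KS,Br,DR}. In the top degree we use Hopf's cancellation trick \cite{Ep}, in a form close to White's theorem on least area maps \cite{Wh}. What is needed beyond this is to make one map efficient on many cycles of different dimensions at once. Definition~\ref{d:adm} is patterned on Craw's description of the quotients of uniform algebras \cite{Da}. The passage from real to integral cycles by rescaling is in the spirit of \cite{BI}, and the obstruction for $b_1\ge n$ uses the argument of Allard's constancy lemma \cite{Al}.

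Section~\ref{s:deform} contains the deformation results, and Section~\ref{s:models} the algebraic and geometric preparations. Stable systoles are treated in Section~\ref{s:systoles}, and stable norms in Section~\ref{s:norms}.

\section{Deformations of maps and volumes of cycles}\label{s:deform}

In this section $(Y,h)$ is a connected Riemannian manifold without boundary, not necessarily compact. Singular simplices are smooth. As in \cite{DR}, a map is {\em $\pi$-surjective} if it induces an epimorphism of fundamental groups.

\begin{defin}
A subset $A\subset M$ is {\em thin} if it is a finite union of images of smooth simplices of dimension $\le n-2$.
\end{defin}

By general position, $M\setminus A$ is connected and its inclusion in $M$ is $\pi$-surjective.

\begin{lem}\label{l:low}
Let $f:M\to Y$ be smooth and $\pi$-surjective, where $M$ need not be orientable, and let $A$ be thin. Let $z\in H_k(M;\Z)$, $1\le k\le n-2$, and let $c'$ be an integral cycle representing $f_*z$. For every $\eps>0$ there are a smooth map $f'\simeq f$ equal to $f$ on $A$ and a cycle $c$ representing $z$ such that the volume of $c$ with respect to $f'^*h$ is at most $\vol(c')+\eps$.
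\end{lem}

The cycle $c$ will be a finite sum of smooth maps of compact oriented manifolds with corners whose boundaries cancel. Its support is thin, and $\|z\|_g\le\vol_g(c)$ for every metric $g$.

\begin{proof}
Represent $z$ by a simplicial cycle $c_0$ of a smooth triangulation with ordered vertices. After moving the triangulation by a generic diffeomorphism close to the identity, $\sigma^{-1}(A)$ has measure zero for every $k$-simplex $\sigma$. Write
\[
c'=f_\#c_0+\sum\nolimits_\mu\pm\partial\tau_\mu
\]
with singular $(k+1)$-simplices $\tau_\mu$ in $Y$. Choose disjoint small embedded $(k+1)$-simplices $\tilde\tau_\mu$ in $M$ that miss $A$ and the support of $c_0$. Since $Y$ is connected, we can deform $f$ near them so that $f\tilde\tau_\mu=\tau_\mu$. Then $c_1=c_0+\sum\pm\partial\tilde\tau_\mu$ represents $z$, and $f_\#c_1=c'$ as singular chains.

Write $c_1=\sum_\nu\epsilon_\nu\sigma_\nu$ with $\epsilon_\nu=\pm1$, where equal simplices occur with equal signs. Apart from the terms that make up $c'$, the terms can be grouped in pairs $(\nu,\nu')$ with $f\sigma_\nu=f\sigma_{\nu'}$ and $\epsilon_\nu=-\epsilon_{\nu'}$. Choose finitely many disjoint closed balls $D$ in the interior of $\Delta^k$ such that all $\sigma_\nu(D)$ miss $A$, and such that the rest of $\Delta^k$ contributes less than $\eps/2$ to $\sum\vol(f\sigma_\nu)$. Let $A_1$ be the union of $A$ and the support of $c_1$.

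For each pair $(\nu,\nu')$ and each ball $D$, with center $x_0$, we construct an embedding $B:D\times[0,1]\to M$ such that
\begin{enumerate}
\item $B(\cdot,0)=\sigma_\nu|_D$ and $B(\cdot,1)=\sigma_{\nu'}|_D$;
\item the sets $B(D\times(0,1))$ miss $A_1$ and one another;
\item the loop $fB(x_0,\cdot)$ is null-homotopic.
\end{enumerate}
Near $\sigma_\nu(D)$ the set $A_1$ is a submanifold of codimension $\ge2$. So we can join $\sigma_\nu(x_0)$ to $\sigma_{\nu'}(x_0)$ by embedded arcs whose interiors miss $A_1$ and one another, and which leave a common end point in distinct normal directions. By $\pi$-surjectivity we can choose them to satisfy (3). Now push $\sigma_\nu(D)$ off in the direction of its arc, while shrinking it quickly to a tiny disk, and do the same at the other end. Join the two tiny disks by a thin tube along the arc. Their parametrizations can be matched, because the space of $k$-frames in $\R^{n-1}$ is connected.

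View $u=fB$ as a loop in the space of maps $D\to Y$. Evaluation at $x_0$ is a homotopy equivalence of this space with $Y$, so the loop is null-homotopic. Fix a small $\delta>0$. Let $\phi(t)$ be equal to $t$ near $0$ and near $1$. On $[0,1/2]$ let it rise smoothly to $\delta$ and return to $0$, being constant near $1/2$, and on $(1/2,1]$ let $\phi(t)=1-\phi(1-t)$. The map $u'(x,t)=u(x,\phi(t))$ is smooth, because $u(\cdot,0)=u(\cdot,1)$, and it is also a null-homotopic loop. Hence $u$ is homotopic to $u'$ relative to a neighborhood of $D\times\{0,1\}$. By (2) these homotopies extend to a homotopy of $f$ that is stationary on $A_1$. Let $f'$ be the resulting smooth map.

Add the boundaries $\pm\partial B$ to $c_1$ so that the paired disks cancel. This gives a cycle $c$ in which they are replaced by the sides $B(\partial D\times[0,1])$. The volume of $u'$ on $\partial D\times[0,1]$ tends to zero with $\delta$, and the lemma follows.
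\end{proof}

\begin{defin}
A {\em $k$-integrand} on $Y$ is a continuous function $\Phi\ge0$ on $\Lambda^kTY$ with $\Phi(t\xi)=|t|\Phi(\xi)$. For a Lipschitz map $u$ of a compact $k$-manifold to $Y$ we put $\Phi(u)=\int\Phi(\Lambda^kdu)$. For a chain we put $\Phi(\sum r_\nu\sigma_\nu)=\sum|r_\nu|\Phi(\sigma_\nu)$.
\end{defin}

We need two examples: the volume $\xi\mapsto|\xi|$, and $\Phi_\beta(\xi)=|\iota_\beta\xi|$ for a $1$-form $\beta$. On a $k$-dimensional submanifold $Z$, the second one gives the integral of the norm of $\beta|_Z$.

\begin{lem}\label{l:top}
Let $f:M\to Y$ be smooth and $\pi$-surjective, let $A$ be thin, and let $c'$ be an integral cycle representing $f_*[M]$. Given finitely many $n$-integrands $\Phi_i$ and $\eps>0$, there is a smooth map $f'\simeq f$ equal to $f$ on $A$ with $\Phi_i(f')\le\Phi_i(c')+\eps$ for all $i$.
\end{lem}

\begin{proof}
It suffices to find a Lipschitz map $f'$ that equals $f$ near $A$. Indeed, under mollification away from $A$ the differentials converge boundedly and almost everywhere.

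Let $c_0=\sum\pm\sigma$ be the fundamental cycle of a smooth triangulation, and write $c'=f_\#c_0+\sum\pm\partial\tau_\mu$. Expand the right side, without cancelling, as $\sum\epsilon_\nu u_\nu$ with $\epsilon_\nu=\pm1$. Choose finitely many disjoint closed balls $D$ in the interior of $\Delta^n$ such that all $\sigma(D)$ miss $A$, and such that the rest of $\Delta^n$ contributes less than $\eps$ to $\sum_{i,\nu}\Phi_i(u_\nu)$.

Take disjoint small balls $E_\mu\subset M$ that miss $A$ and the $\sigma(D)$. Precompose $f$ with a map, supported near these balls, that collapses each $E_\mu$ to a point and is injective elsewhere. This does not change $\Phi_i(f)$. Then redefine $f$ on $E_\mu$. On an outer shell it runs along a path to a vertex of $\tau_\mu$. The inner ball is wrapped once around $\partial\Delta^{n+1}$, with the sign of $\tau_\mu$, and is then mapped by $\tau_\mu$. The homotopy class of $f$ is unchanged, since $\tau_\mu|_{\partial\Delta^{n+1}}$ is null-homotopic.

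We now have disjoint smooth embeddings $\sigma_{\nu,D}:D\to M\setminus A$, of orientation sign $\epsilon_\nu$, with $f\sigma_{\nu,D}=u_\nu|_D$. The rest of $M$ contributes less than $\eps$ to each $\Phi_i(f)$. Apart from the terms of $c'$, the indices come in pairs with $u_\nu=u_{\nu'}$ and $\epsilon_\nu=-\epsilon_{\nu'}$. It remains to remove the contributions of the paired balls, one pair at a time.

Let $D_1,D_2\subset M$ be such a pair, and let $p\in\partial D$. Join the two images of $p$ by a smooth embedded arc $\gamma$ whose interior misses $A$ and all the balls, and for which the loop $f\gamma$ is null-homotopic. This is possible by $\pi$-surjectivity, since $n\ge3$. A small regular neighborhood $E$ of $X=D_1\cup\gamma\cup D_2$ is a ball. Collapsing it gives a Lipschitz map $\rho:M\to M$, homotopic to the identity by a homotopy supported near $E$, with
\[
\rho(E)=X,\qquad \rho(\partial E)\subset\partial D_1\cup\gamma\cup\partial D_2,
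\]
which maps $M\setminus E$ bijectively onto $M\setminus X$.

Let $Q$ be the wedge of $D$ and a $2$-disk $B^2$, with $p$ identified with a point of $\partial B^2$, and put $Q_0=\partial D\vee B^2\simeq S^{n-1}$. The map $f|_X$ factors by Lipschitz maps as $X\stackrel{\pi}{\to}Q\to Y$, where $\pi$ identifies $D_1$ and $D_2$ with $D$ and wraps $\gamma$ around $\partial B^2$. The degree of $\pi\rho:\partial E\to Q_0$ is $\epsilon_\nu+\epsilon_{\nu'}=0$, so this map has a Lipschitz extension $E\to Q_0$. As $Q$ is contractible, the extension is homotopic to $\pi\rho|_E$ in $Q$ relative to $\partial E$. Use it to redefine $f\rho$ on $E$. The new map has rank $<n$ on $E$, because $\dim Q_0=n-1$. Its integrals over $M\setminus E$ are those of $f$ over $M\setminus X$, as required.
\end{proof}

\begin{thm}\label{t:pull}
Let $f:M\to Y$ be $\pi$-surjective. Let $z_i$ be finitely many integral homology classes of $M$ of degrees between $1$ and $n-2$, and let $c_i$ be integral cycles representing $f_*z_i$. Let $c$ be an integral cycle representing $f_*[M]$, and let $\beta_l$ be finitely many closed $1$-forms on $Y$. For every $\eps>0$ there is a metric $g$ on $M$ such that
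\begin{enumerate}
\item $\|f^*[\omega]\|_g$ is at most the comass of $\omega$, for each closed form $\omega$ on $Y$;
\item $\|z_i\|_g\le\vol(c_i)+\eps$;
\item $\vol(M,g)\le\vol(c)+\eps$ and $\|\PD f^*[\beta_l]\|_g\le\Phi_{\beta_l}(c)+\eps$.
\end{enumerate}
If $c$ and {\rm(3)} are omitted, $M$ need not be orientable.
\end{thm}

\begin{proof}
Make $f$ smooth and apply Lemma~\ref{l:low} to the $z_i$ in turn, each time adding the support of the new cycle to $A$. Then apply Lemma~\ref{l:top} to the volume and the $\Phi_{\beta_l}$. Let $f'$ be the final map, and put $g=f'^*h+\delta g_0$ for a fixed metric $g_0$. Then $f'$ is $1$-Lipschitz, which gives (1). As $\delta\to0$, the volumes of our cycles and of $M$ tend to their volumes with respect to $f'^*h$. Finally, for $\alpha=f'^*\beta_l$ we have
\[
\|\PD[\alpha]\|_g\le\int_M|\alpha|_g\,d\vol_g\longrightarrow\Phi_{\beta_l}(f').
\]
The inequality holds because $|\alpha\wedge\omega|\le|\alpha|$ for $(n-1)$-forms $\omega$ of comass $\le 1$. The convergence follows from $|\alpha|_g|e|_g=|\iota_\alpha e|_g$ for $e\in\Lambda^nTM$.
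\end{proof}

\section{Models and auxiliary lemmas}\label{s:models}

Let $L_k=S^k$ for odd $k$, and let $L_k$ be the James construction $JS^k\simeq\Omega S^{k+1}$ for even $k$, see \cite{Ha}. Let $\xi$ generate $H^k(L_k;\Z)$. The homology of $L_k$ is torsion free, and the cells form a basis dual to the non-zero classes $\xi^i/i!$. A map $S^k\to S^k$ of degree $d$ induces a self-map of $L_k$ that multiplies $\xi$ by $d$.

Put $Y_1=\R/\Z$. For $2\le k\le n$ let $Y_k$ be an open subset of a Euclidean space that is homotopy equivalent to the $(n+1)$-skeleton of $L_k$. It inherits the class $\xi$ and the self-maps. The next lemma is well known \cite{KS,Br,DR}.

\begin{lem}\label{l:maps}
Let $X$ be a finite complex of dimension $\le n$, and let $u\in H^k(X;\Q)$. For all sufficiently divisible $m\ge 1$ there is a map $X\to Y_k$ that pulls $\xi$ back to $mu$. If $k=1$ and $u$ is integral, $m=1$ is allowed.
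\end{lem}

\begin{proof}
The case $k=1$ is clear. For $k\ge2$ the telescope of the self-maps of $L_k$ of degrees $2,3,\dots$ is the rationalization of $L_k$, which is $K(\Q,k)$ by Serre's finiteness theorem. A map of $X$ to the telescope factors through a finite stage up to homotopy. Now use cellular approximation.
\end{proof}

\begin{lem}\label{l:product}
Let $a_1,\dots,a_N$ be a homogeneous basis of $H^{>0}(M;\Q)$ whose elements of degree one form a basis of $H^1(M;\Z)$. Let $w_1,\dots,w_N>0$, and define a norm on $H_k(M;\R)$ by
\[
|z|_w=\sum\nolimits_I|\la a^I,z\ra|\,w^I,
\]
where $I$ runs over the exponents of the monomials of degree $k$. Then there is a metric $g$ with $\|a_j\|_g\le1/w_j$ for all $j$, and with
\[
\|z\|_g\le C|z|_w
\]
for all $z$ of positive degree $\ne n-1$ and for $z=\PD a_j$, $\deg a_j=1$. The constant $C$ depends only on $n$ and $N$.
\end{lem}

\begin{proof}
For each $k\le n$ fix a closed form on $Y_k$ representing $\xi$, a metric $h_k$ for which it has comass $\le1$, and integral cycles $e_{k,i}$ dual to the non-zero classes $\xi^i/i!$, $ik\le n$. For $k=1$ take the standard choices. None of this depends on $M$.

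Put $k_j=\deg a_j$. Lemma~\ref{l:maps} gives a map $f:M\to Y=\prod Y_{k_j}$ with $f^*\xi_j=m_ja_j$, where $m_j=1$ if $k_j=1$. It is $\pi$-surjective. Give $Y$ the product of the metrics $(w_j/m_j)^{2/k_j}h_{k_j}$. Then $\xi_j/m_j$ is represented by a form of comass $\le1/w_j$. The cross products $e_I=\prod e_{k_j,I_j}$ satisfy $\vol(e_I)\le Cw^I/m^I$. By the K\"unneth formula, for integral $z$ the class $f_*z$ is represented by the integral cycle
\[
c(z)=\sum\nolimits_I\pm\frac{m^I}{I!}\la a^I,z\ra\,e_I,
\]
whose volume is at most $C|z|_w$.

Let $k_j=1$, and let $\beta=dt_j$ be the form on the $j$-th factor. Then $\Phi_\beta(e_I)$ is zero if $I_j=0$, and is at most $\vol(e_I)/w_j$ if $I_j=1$. Since $\la a_ju,[M]\ra=\pm\la u,\PD a_j\ra$, we get $\Phi_\beta(c([M]))\le C|\PD a_j|_w$.

In each degree $\le n-2$ choose finitely many integral classes $z_i$ such that the convex hull of the $\pm z_i/|z_i|_w$ contains the $|\cdot|_w$-ball of radius $1/2$. Theorem~\ref{t:pull} completes the proof.
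\end{proof}

The Wirtinger norm is indeed a norm on the polynomials of a given degree in given variables. To see that $|P|>0$ for $P\neq0$, rescale the variables separately, which reduces the claim to a monomial, and substitute sums of coordinate forms in disjoint sets of coordinates.

\begin{lem}\label{l:generated}
Let homogeneous classes $a_1,\dots,a_N$ generate the algebra $H^{>0}(M;\R)$. Then $\|u\|=\min\{|P|\mid P(a)=u\}$ is an admissible graded norm. It satisfies $\|a_j\|\le1$ and
$\|z\|=\max\{\la P(a),z\ra\mid|P|\le1\}$.
\end{lem}

\begin{proof}
This is a quotient norm, which gives the formula for its dual. It is admissible because $|P(Q_1,\dots,Q_r)|\le|P|$ when all $|Q_i|\le1$.
\end{proof}

We call it the norm {\em generated} by the $a_j$. The next two lemmas do not use the orientability of $M$.

\begin{lem}\label{l:tori}
Fix an admissible norm, rational classes $a_1,\dots,a_N$ of norm $\le1$, and classes $\alpha_1,\dots,\alpha_r\in H^1(M;\Q)$. Let $z\in H_k(M;\Q)$, $k\ge1$, and let $\eps>0$. There is a finite disjoint union $Z(z)$ of oriented flat $k$-tori, with constant forms $\omega_j$ and $\beta_l$ having rational periods, such that
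\begin{enumerate}
\item $\int_{Z(z)}P(\omega,\beta)=\la P(a,\alpha),z\ra$ for all polynomials $P$ of degree $k$;
\item the $\omega_j$ have comass $\le1$, and $\vol Z(z)<\|z\|+\eps$;
\item $\int_{Z(z)}|\beta_l|<\|\alpha_l\cap z\|+\eps$ if $k\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $r=0$. A tuple $\omega$ of forms of comass $\le1$ on the oriented space $\R^k$ defines the functional $P\mapsto P(\omega)\in\Lambda^k(\R^k)^*=\R$. Let $K$ be the convex hull of these functionals. It is compact, and it is symmetric because we can reflect $\R^k$. Its support function is $|P|$, so it is the unit ball of the dual norm.

By admissibility the functional $\mu(P)=\la P(a),z\ra$ lies in $\|z\|K$. Take a rational $v$ with $\|z\|<v<\|z\|+\eps$. Then $\mu/v$ is a rational interior point of $K$. The tuples with rational coefficients are dense among those we consider. Hence
\[
\mu(P)=\sum\nolimits_\nu v_\nu P(\omega^\nu),\qquad v_\nu\in\Q_{>0},\quad\sum v_\nu=v,
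\]
with finitely many rational tuples $\omega^\nu$. Take the tori $\R^k/(v_\nu\Z\times\Z^{k-1})$ with the forms $\omega^\nu$.

Now let $r$ be arbitrary. For $I\subset\{1,\dots,r\}$ with $|I|\le k$, define $z_I$ by $\la u,z_I\ra=\la\alpha_Iu,z\ra$, where $\alpha_I=\prod_{l\in I}\alpha_l$. Let $T^I$ be a product of circles of length $\delta$ indexed by $I$. On it let $\beta_l$ be the constant form of period one on the $l$-th circle if $l\in I$, and zero otherwise. For $|I|<k$ let $Z_I$ be the product of $T^I$ with the tori just constructed for $z_I$, with the forms pulled back from the two factors. For $|I|=k$ let $Z_I=T^I$, with $\omega_j=0$ and with one of the $\beta_l$, $l\in I$, multiplied by $\la\alpha_I,z\ra$. Let $Z(z)$ be the union of the $Z_I$.

A form $\beta_I\wedge Q(\omega)$ of degree $k$ vanishes on $Z_{I'}$ unless $I\subset I'$ and $\deg Q\le k-|I'|$, that is, unless $I=I'$. This gives (1). The volume of $Z_I$ is $O(\delta^{|I|})$. The integral of $|\beta_l|$ over $Z_I$ is zero for $l\notin I$, and is $O(\delta^{|I|-1})$ for $l\in I$. For $I=\{l\}$ and $k\geq 2$ it equals the volume of the tori constructed for $z_I=\pm\alpha_l\cap z$. So (2) and (3) hold for small $\delta$.
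\end{proof}

\begin{lem}\label{l:average}
Let $p:W\to Y$ be a regular covering whose deck group $G$ is finitely generated abelian and acts trivially on $H_k(W;\Q)$. Let $y\in H_k(W;\Q)$, and let $c$ be a rational cycle representing $p_*y$. Given finitely many $k$-integrands $\Phi_i$ on $Y$, which we lift to $W$, and $\eps>0$, there is a rational cycle $\hat c$ representing $y$ with $\Phi_i(\hat c)\le\Phi_i(c)+\eps$.
\end{lem}

\begin{proof}
Take a cycle $c_0$ representing $y$. After adding the boundary of a lifted chain we have $p_\#c_0=c$. Let $\tilde c$ be a lift of $c$, simplex by simplex. Then $c_0-\tilde c$ is a finite linear combination of chains $\gamma\sigma-\sigma$ with $\gamma\in G$. Let $\hat c$ be the average of the translates of $c_0$ over a large box $F\subset G$. It represents $y$. The average of $\tilde c$ contributes at most $\Phi_i(c)$. The average of $\gamma\sigma-\sigma$ contributes at most $\Phi_i(\sigma)\,|\gamma F\triangle F|/|F|$, which tends to zero as $F$ grows.
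\end{proof}

\section{The cup product and stable systoles}\label{s:systoles}

Write $s(g)=(\stsys_k(g))_{k\in J}$.

\begin{thm}\label{t:systoles}
For every closed oriented manifold $M^n$, $n\ge3$, there is a constant $C$ with the following properties.
\begin{enumerate}
\item Every metric $g$ satisfies $\Psi_k(s(g))\le C\stsys_k(g)$ for all $k\in J$.
\item For every positive tuple $s=(s_k)_{k\in J}$ there is a metric $g$ with
\[
s_k\le\stsys_k(g)\le C\Psi_k(s)\quad\text{for all }k\in J.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is the argument of \cite{Gr,BK}. For a lattice of rank $b$ in a normed space, the first minimum times the last minimum of the dual lattice is bounded in terms of $b$ \cite{Ban}. Hence $H^j(M;\R)$ is spanned by integral classes of comass norm $\le C/\stsys_j(g)$. Let $z$ realize $\stsys_k(g)$, and let $\lambda\in S(z)$. By multilinearity, some product of these classes of type $\lambda$ takes a non-zero integer value on $z$. Therefore $1\le C's(g)^{-\lambda}\|z\|_g$, which proves (1).

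For (2), note that only finitely many sets $S(z)$ occur, and that $S(z)$ depends only on the line through $z$. So there is a finite list of primitive integral classes on which all the minima in Definition~\ref{d:type} are attained, for all $s$. For each listed class of degree $n-1$ fix a homogeneous basis $(a_j)$ of the integral cohomology in positive degrees, modulo torsion, that contains its Poincar\'e dual. If $b_1(M)=0$, fix any such basis.

Given $s$, choose listed classes $z_k$ at which the minima $\Psi_k(s)$ are attained. Apply Lemma~\ref{l:product} to the basis attached to $z_{n-1}$, with $w_j=s_{\deg a_j}$. A non-zero lattice class of degree $k$ takes a non-zero integer value on some $a_j$, and $\|a_j\|_g\le1/s_k$. Thus $\stsys_k(g)\ge s_k$. On the other hand,
\[
\stsys_k(g)\le\|z_k\|_g\le C|z_k|_w\le C'\max_{\lambda\in S(z_k)}s^\lambda=C'\Psi_k(s).
\]
The constant $C'$ does not depend on $s$, since finitely many classes and bases are involved.
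\end{proof}

\begin{cor}\label{c:monomial}
Let $k\in J$, and let $p=(p_j)_{j\in J}$ be non-negative real numbers. An inequality $\prod_j\stsys_j^{p_j}\le C\stsys_k$ holds for all metrics on $M$, with some $C$, if and only if $p\in\conv S(z)$ for every non-zero $z\in H_k(M;\Q)$.
\end{cor}

\begin{proof}
By the two parts of Theorem~\ref{t:systoles}, such an inequality holds if and only if $s^p\le C'\Psi_k(s)$ for some $C'$ and all $s$. Take logarithms. A linear function $\la p,\cdot\ra$ is bounded above by a constant plus $\max_{\lambda\in S(z)}\la\lambda,\cdot\ra$ exactly when $p\in\conv S(z)$, by the separation theorem.
\end{proof}

\begin{cor}\label{c:cat}
For every closed orientable manifold of dimension $n\ge3$ we have $\stsyscat M=\cl_\Q M$.
\end{cor}

\begin{proof}
Take $k=n$. The maximum of $\sum p_j$ on $\conv S([M])$ is attained on $S([M])$, and by Poincar\'e duality it equals $\cl_\Q M$.
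\end{proof}

\begin{rem}
The constraints in Theorem~\ref{t:systoles} need not be monomial. For $M=(S^2\times S^4\times S^7)\,\#\,(S^3\times S^3\times S^7)$ we obtain
\[
\min\{\stsys_2\stsys_4,\ \stsys_3^2\}\le C\stsys_6 .
\]
By Corollary~\ref{c:monomial}, no product of non-negative powers of the other stable systoles is bounded by a multiple of $\stsys_6$.
\end{rem}

\begin{rem}
The last remark of \cite{DR} asks whether a valid inequality \eqref{eq:gromov} with $k=n$ and $m=\cl_\Q M$ must come from a non-zero product of classes of degrees $k_1,\dots,k_m$. It need not. The manifold $(T^2\times S^3\times S^3)\,\#\,\CP^4$ has cup-length $4$, and has non-zero products of degrees $(1,1,3,3)$ and $(2,2,2,2)$. Hence the inequality for $(1,2,2,3)$ holds. All products of these degrees vanish.
\end{rem}

\section{The cup product and stable norms}\label{s:norms}

A graded norm is {\em submultiplicative} if $\|ab\|\le\|a\|\,\|b\|$. An admissible norm, and so every comass norm, becomes submultiplicative after multiplication by a constant depending on $n$.

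\begin{thm}\label{t:coarse}
Every submultiplicative graded norm on the cohomology of $M$ is $C$-close, in all degrees $\ne n-1$, to the comass norm of a metric. The constant $C$ depends only on $n$ and the Betti numbers.
\end{thm}

\begin{proof}
By John's theorem and Hermite reduction, a lattice of rank $b$ in a normed space has a basis with $\sum|t_j|\,\|a_j\|\le C(b)\|\sum t_ja_j\|$ for all real $t_j$. Choose such a basis of the integral lattice in each $H^k(M;\R)$, and apply Lemma~\ref{l:product} with $w_j=1/\|a_j\|$. Then $\|u\|_g\le C\|u\|$ on cohomology. Submultiplicativity gives $|\la a^I,z\ra|w^I\le\|z\|$. Hence $\|z\|_g\le C\|z\|$ on homology in degrees $\ne n-1$, and this is the opposite inequality by duality.
\end{proof}

\begin{thm}\label{t:sharp}
Let $M$ be a closed connected manifold of dimension $n\ge3$.
\begin{enumerate}
\item For every admissible norm and every $R>1$ there is a metric whose comass norm is $R$-close to it in all degrees $\le n-2$. Here $M$ need not be orientable.
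\item Let $M$ be orientable. The closure of the set of comass norms, in all degrees $1,\dots,n$, equals the set of admissible norms if and only if $b_1(M)<n$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of {\rm(1)} and of sufficiency in {\rm(2)}]
Fix an admissible norm and $\eps>0$. Choose rational cohomology classes $a_1,\dots,a_N$ of norm $\le1$, and finitely many rational homology classes $z_i$ of norm $\le1$ and degree $\le n-1$. We require that in each of these degrees the convex hulls of the $\pm a_j$ and of the $\pm z_i$ contain the balls of radius $1-\eps$. By duality it suffices to find a metric with
\begin{equation}\label{eq:goal}
\|a_j\|_g\le1,\qquad\|z_i\|_g\le\|z_i\|+\eps,\qquad\vol(M,g)\le\|[M]\|+\eps .
\end{equation}
Let $\alpha_1,\dots,\alpha_r$ be the Poincar\'e duals of those $z_i$ that have degree $n-1$. Let $\mathcal Z$ consist of the other $z_i$ and of $[M]$. For (1) we omit the $\alpha_l$ and $[M]$.

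\m{\em Step 1: a model containing the tori.} Let $Z$ be the disjoint union of the manifolds $Z(z)$, $z\in\mathcal Z$, of Lemma~\ref{l:tori}. Put $k_j=\deg a_j$ and
\[
Y=\prod\nolimits_jY_{k_j}\times(Y_1)^r\times\R^{2n+1}=(\R^d/\Z^d)\times Y',
\]
where $Y'$ is simply connected. Lemma~\ref{l:maps}, with one common $m$, gives a map $f:M\to Y$ that pulls the generators back to $ma_j$ and $m\alpha_l$. It also gives a map $Z\to Y$ that pulls them back to $m[\omega_j]$ and $m[\beta_l]$. By general position we regard $Z$ as a submanifold of $Y$.

Represent the generators, divided by $m$, by closed forms on $Y$. After adding exact forms, they agree near $Z$ with the pullbacks of $\omega_j$ and $\beta_l$ under a tubular retraction. We keep the names $\omega_j$ and $\beta_l$ for them. Choose a metric $h$ on $Y$ that induces the flat metric on $Z$ and makes the retraction $1$-Lipschitz near $Z$. Multiply $h$ by a function that equals $1$ near $Z$ and is large enough elsewhere. Then each $\omega_j$ has comass $\le1$ on all of $Y$.

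The products of our forms span $H^*(Y;\R)$. So $Z(z)$ represents $f_*z$ rationally, by Lemma~\ref{l:tori}(1).

\m{\em Step 2: making the map $\pi$-surjective.} Let $\Gamma=f_*\pi_1(M)\subset\Z^d$, a group of rank $b\le b_1(M)$. For $q\ge1$ put $W_q=(\R^d/q\Gamma)\times Y'$. The homology of $W_q$ is torsion free, and the lifted forms generate its real cohomology. The map $f$ lifts to a $\pi$-surjective map $f_1:M\to W_1$. The deck transformations of $W_1\to Y$ are translations, so they are homotopic to the identity. Lemma~\ref{l:average} gives rational cycles $c(z)$ in $W_1$ that represent $f_{1*}z$ and satisfy
\begin{equation}\label{eq:cost}
\vol c(z)<\|z\|+\eps,\qquad\Phi_{\beta_l}(c([M]))<\|\PD\alpha_l\|+\eps .
\end{equation}
In degrees $\le n-2$ we may replace $z$ and $c(z)$ by a common multiple for which both are integral. Theorem~\ref{t:pull} then proves (1).

\m{\em Step 3: clearing the denominators of the top cycle.} Now assume $b_1(M)<n$. Let $q$ be a common denominator of the coefficients of $c([M])$. Lift $h$ to $W_q$ and multiply it by $q^{-2}$. Lift the forms and multiply each by $q^{-\deg}$. This preserves their comasses.

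The covering $W_q\to W_1$ has $q^b$ sheets. For a $k$-cycle $c$ in $W_1$ let $c_q$ be $q^{k-b}$ times the sum of all its lifts. With the rescaled metric and forms, $c_q$ has the same volume as $c$, the same values of $\Phi_{\beta_l}$, and the same integrals of all $P(\omega,\beta)$. Since $n-b\ge1$, the cycle $c([M])_q$ is integral.

Define $f_q:M\to W_q$ by composing $f_1$ with multiplication by $q$, which is a diffeomorphism $\R^d/\Gamma\to\R^d/q\Gamma$, and with the self-maps of degree $q^{k_j}$ of the factors $Y_{k_j}$ of $Y'$. This map is $\pi$-surjective, and it pulls the classes of the rescaled forms back to $a_j$ and $\alpha_l$. Hence $c(z)_q$ represents $f_{q*}z$ rationally. As there is no torsion, $c([M])_q$ represents $f_{q*}[M]$ integrally. Apply Theorem~\ref{t:pull} to $f_q$, passing to multiples in degrees $\le n-2$. In view of \eqref{eq:cost}, we obtain \eqref{eq:goal}.
\end{proof}

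\begin{proof}[Proof of necessity in {\rm(2)}]
Suppose that $b_1(M)\ge n$ and that every admissible norm is a limit of comass norms. Take linearly independent classes $a_1,\dots,a_n\in H^1(M;\Z)$, and put
\[
d=\la a_1\cdots a_n,[M]\ra,\qquad v=|d|+\tfrac12 .
\]
Choose $u_j\in H^{n-1}(M;\R)$ with $\la a_iu_j,[M]\ra=v\delta_{ij}$. Let $t$ run over the unit vectors $e_i$ and $(e_i+e_j)/\sqrt2$, $i<j$, of $\R^n$, regarded also as constant $1$-forms. Put $a_t=\sum t_ia_i$ and $u_t=\sum t_iu_i$.

For a polynomial $P$ of degree $n$ in the corresponding variables we have
\[
\la P(a_t,u_t),[M]\ra=\frac{d+v}2\,P(t,*t)+\frac{d-v}2\,P(t,-{*t}).
\]
Indeed, since $n\ge3$, a monomial of degree $n$ has either $n$ factors of degree one or one factor of each kind, and the formula is clear in both cases. Thus the left side is at most $v|P|$.

Consider the norm generated by the $a_t$, the $u_t$, and $\kappa$ times a fixed homogeneous basis of $H^{>0}(M;\R)$. The polynomials with $|P|\le1$ form a compact set, and setting variables equal to zero does not increase $|P|$. So Lemma~\ref{l:generated} gives $\|[M]\|\le v+o(1)$ as $\kappa\to0$. By our assumption there is a sequence of metrics of volume $\le v+o(1)$, with closed forms $\omega_t\in a_t$ and $\eta_t\in u_t$ of comass $\le1+o(1)$.

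Define vector fields $X_t$ by $\iota_{X_t}d\vol=\eta_t$, and identify vectors with covectors. The $X_t$ are divergence free, $|X_t|\le1+o(1)$, and $\int\la\omega_t,X_t\ra=v$. It follows that the volume tends to $v$, and that $\omega_t-X_t$ and $|\omega_t|-1$ tend to zero in $L^2$.

Write $\omega_i$ and $X_i$ when $t=e_i$. For $t=(e_i+e_j)/\sqrt2$ the form $\omega_t-(\omega_i+\omega_j)/\sqrt2$ is exact. It is therefore $L^2$-orthogonal to $X_t-(X_i+X_j)/\sqrt2$, from which it differs by $o(1)$ in $L^2$. So it tends to zero in $L^2$, and hence $\la\omega_i,\omega_j\ra-\delta_{ij}\to0$ in $L^1$. With $\mathcal J=|\omega_1\wedge\dots\wedge\omega_n|$ we conclude that
\[
\mathcal J-1\to0\quad\text{and}\quad E_{ij}=\mathcal J\delta_{ij}-\la\omega_i,X_j\ra\to0\quad\text{in }L^1 .
\]

Let $\phi:M\to\R^n/\Z^n$ be a map with $\phi^*dy_i=\omega_i$, and let $\mu(y)$ be the number of preimages of $y$. By the area formula, $\mu\,dy=\phi_*(\mathcal J\,d\vol)$. In particular the mean $\bar\mu$ of $\mu$ tends to $v$. The measures $B_{ij}=\phi_*(E_{ij}\,d\vol)$ tend to zero in total variation. For every smooth $\psi$ on the torus we have $\int_MX_j(\psi\circ\phi)=0$. This means that $\partial_j\mu=\sum_i\partial_iB_{ij}$ as distributions, and so
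\[
\mu-\bar\mu=\sum\nolimits_{i,j}\Delta^{-1}\partial_i\partial_jB_{ij}.
\]
The operators $\Delta^{-1}\partial_i\partial_j$ on the torus are of weak type $(1,1)$, by the periodic form of the Calder\'on--Zygmund theorem \cite[Ch.~II]{St}. Applying this to mollifications and passing to the limit, we see that the set $\{|\mu-\bar\mu|>1/4\}$ has measure at most $C\sum\|B_{ij}\|$, which tends to zero. But $\mu$ is integer valued almost everywhere and $\bar\mu\to|d|+1/2$, so eventually this set has full measure. This is a contradiction.
\end{proof}

The next result shows that the degree $n-1$ cannot be added in Theorem~\ref{t:coarse} or in Theorem~\ref{t:sharp}(1).

\begin{prop}\label{p:codim}
Let $\Sigma$ be the surface of genus two, and let $M=\Sigma\times T^{n-2}$. For every $R$ there is an admissible norm that is not $R$-close to any comass norm in the two degrees $1$ and $n-1$.
\end{prop}

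\begin{proof}
Let $p_1,q_1,p_2,q_2$ be a symplectic basis of $H^1(\Sigma;\Z)$, and let $r$ be a large integer. The classes
\[
a_1=p_1,\quad a_2=rq_1+q_2,\quad a_3=q_1,\quad a_4=p_2
\]
also form a basis, and $\la a_1a_2,[\Sigma]\ra=r$. Let $\gamma_i$ be the dual basis of $H_1(\Sigma;\Z)$, and put $z_i=\gamma_i\times[T^{n-2}]$. Take the norm generated by the $a_i$ and the standard classes $t_j\in H^1(T^{n-2})$. The value $\la P(a,t),z_i\ra$ is, up to sign, one coefficient of $P$. Substituting an orthonormal coframe for the variables of that monomial, and zero for the others, shows that it is at most $|P|$. So $\|z_i\|\le1$.

Suppose that this norm is $R$-close to the comass norm of $g$ in degrees $1$ and $n-1$. Then $a_i$ and $t_j$ are represented by forms $\omega_i$ and $\tau_j$ of norm $\le2R$. Smoothing real cycles that represent $z_i$, we obtain closed $1$-forms $\beta_i$ Poincar\'e dual to $z_i$ with $\int_M|\beta_i|\le2R$. Their classes are integral and span $H^1(\Sigma;\R)$.

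The $\tau_j$ define a map $M\to T^{n-2}$ with Jacobian $\le(2R)^{n-2}$. By the coarea formula it has a regular fiber $F$ with $\sum_i\int_F|\beta_i|\le\ell$, where $\ell=4(2R)^{n-1}$. This is a closed oriented surface, and $|\int_F\omega_1\wedge\omega_2|=r$. The $\beta_i$ define maps $F\to\R/\Z$. By the coarea formula and Sard's theorem, these maps have regular level curves in general position, one for each $i$, of total length $\le\ell$.

Cut $F$ along these curves. The resulting surface $F'$ has boundary of length $\le2\ell$. The $\beta_i$ are exact on $F'$, and hence $\omega_1=dh_1$ and $\omega_2=dh_2$ there. On a boundary circle $\gamma$ we may subtract a constant from $h_1$, which gives $|\int_\gamma h_1\,dh_2|\le(2R)^2\operatorname{length}(\gamma)^2$. By Stokes' theorem $r\le(2R)^2(2\ell)^2$, which is false for large $r$.
\end{proof}

\begin{rem}
For $b_1(M)<n$, Theorem~\ref{t:sharp} turns the question of the exact range of the stable systoles into multilinear algebra. For instance, for $\CP^3$ the closure of the set of triples $(\stsys_2,\stsys_4,\vol)$ in the open positive octant is
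\[
\{(s_2,s_4,s_6)\mid s_2^2\le2s_4,\ \ s_2s_4\le3s_6\}.
\]
Indeed, let $x,y,w$ have degrees $2,4,6$. The Wirtinger constants $|x^2|=2$, $|x^3|=6$ and $|xy|=3$, see \cite{HK}, are all attained on the K\"ahler form and its normalized square. Since the signs can be adjusted, $|\alpha x^2+\beta y|=2|\alpha|+|\beta|$ and $|\alpha x^3+\beta xy+\gamma w|=6|\alpha|+3|\beta|+|\gamma|$. So admissibility amounts to the two inequalities above together with $s_2^3\le6s_6$, which follows from them.
\end{rem}

\begin{rem}
For $b_1(M)\ge n$ we have shown that the closure of the set of comass norms is smaller than the set of admissible norms, and that the difference involves only the degrees $n-1$ and $n$. We do not have an exact description of the closure in that case. Theorem~\ref{t:systoles} shows that the additional constraints do not affect the stable systoles, up to bounded factors.
\end{rem}

\begin{thebibliography}{BKSW}

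\bibitem[Al]{Al} W.~K.~Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, Proc. Sympos. Pure Math. 44 (1986), 1--28.

\bibitem[Bab]{Bab} I.~Babenko, Asymptotic invariants of smooth manifolds, Russian Acad. Sci. Izv. Math. 41 (1993), 1--38.

\bibitem[BB]{BB} I.~Babenko, F.~Balacheff, Sur la forme de la boule unit\'e de la norme stable unidimensionnelle, Manuscripta Math. 119 (2006), 347--358.

\bibitem[Ban]{Ban} W.~Banaszczyk, Inequalities for convex bodies and polar reciprocal lattices in $\R^n$, II, Discrete Comput. Geom. 16 (1996), 305--311.

\bibitem[BK]{BK} V.~Bangert, M.~Katz, Stable systolic inequalities and cohomology products, Comm. Pure Appl. Math. 56 (2003), 979--997.

\bibitem[BKSW]{BKSW} V.~Bangert, M.~Katz, S.~Shnider, S.~Weinberger, $E_7$, Wirtinger inequalities, Cayley $4$-form, and homotopy, Duke Math. J. 146 (2009), 35--70.

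\bibitem[Br]{Br} M.~Brunnbauer, On manifolds satisfying stable systolic inequalities, Math. Ann. 342 (2008), 951--968.

\bibitem[BI]{BI} D.~Burago, S.~Ivanov, On asymptotic volume of Finsler tori, minimal surfaces in normed spaces, and symplectic filling volume, Ann. of Math. 156 (2002), 891--914.

\bibitem[Da]{Da} A.~M.~Davie, Quotient algebras of uniform algebras, J. London Math. Soc. (2) 7 (1973), 31--40.

\bibitem[DR]{DR} A.~Dranishnikov, Yu.~Rudyak, Stable systolic category of manifolds and the cup-length, arXiv:0812.4637.

\bibitem[Ep]{Ep} D.~B.~A.~Epstein, The degree of a map, Proc. London Math. Soc. (3) 16 (1966), 369--383.

\bibitem[Fe]{Fe} H.~Federer, Real flat chains, cochains and variational problems, Indiana Univ. Math. J. 24 (1974), 351--407.

\bibitem[Gr]{Gr} M.~Gromov, Filling Riemannian manifolds, J. Differential Geom. 18 (1983), 1--147.

\bibitem[Ha]{Ha} A.~Hatcher, Algebraic Topology, Cambridge University Press, 2002.

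\bibitem[HK]{HK} J.~Hebda, M.~Katz, On comass and stable systolic inequalities, arXiv:2411.13966.

\bibitem[Jo]{Jo} M.~Jotz, Hedlund metrics and the stable norm, arXiv:0806.3499.

\bibitem[KR]{KR} M.~Katz, Yu.~Rudyak, Lusternik--Schnirelmann category and systolic category of low-dimensional manifolds, Comm. Pure Appl. Math. 59 (2006), 1433--1456.

\bibitem[KS]{KS} M.~Katz, A.~Suciu, Volume of Riemannian manifolds, geometric inequalities, and homotopy theory, Contemp. Math. 231 (1999), 113--136.

\bibitem[Ry]{Ry} H.~Ryu, Stable systolic category of the product of spheres, arXiv:1007.2913.

\bibitem[St]{St} E.~M.~Stein, Singular Integrals and Differentiability Properties of Functions, Princeton University Press, 1970.

\bibitem[Wh]{Wh} B.~White, Mappings that minimize area in their homotopy classes, J. Differential Geom. 20 (1984), 433--446.

\end{thebibliography}

\end{document}
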